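\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ot}{\otimes}
\newcommand{\de}{\Delta}
\newcommand{\deh}{\hat{\Delta}}
\newcommand{\dop}{\Delta^{\mathrm{op}}}
\newcommand{\Wh}{\hat{W}}
\newcommand{\Mh}{\hat{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\rn}[1]{\lvert #1\rvert_\rho}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\begin{document}
\begin{center}
{\Large\bf Operator amenability and the Drinfeld double}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that the convolution algebra of a locally compact quantum group is operator amenable if and only if the Drinfeld double is amenable. For the bicrossed product of a matched pair of subgroups of a locally compact group $G$, this holds exactly when $G$ is amenable. Two examples follow. The first is a Kac algebra which, together with its dual, is strongly amenable, but whose convolution algebra is not operator amenable. The second has an operator amenable convolution algebra and a non-trivial scaling group.
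\end{abstract}

\section{Introduction}

By a theorem of Johnson \cite{Jo}, a locally compact group $G$ is amenable if and only if the Banach algebra $L^1(G)$ is amenable. Ruan \cite{R1} introduced operator amenability and proved the same statement for the Fourier algebra $A(G)$. Both algebras are convolution algebras $M_*$ of locally compact quantum groups $(M,\de)$. One therefore looks for a common generalization: for which locally compact quantum groups is $M_*$ operator amenable?

This problem goes back to Ruan's work on Kac algebras \cite{R2}, where the discrete case is solved. Operator amenability forces $(M,\de)$ and its dual to be amenable. Sufficient conditions, which involve a form of quasi-centrality, were given by Ruan and Xu \cite{RX} and by Willson \cite{Wi}. Caspers, Lee and Ricard \cite{CLR} discovered that $M_*$ is never operator amenable for a compact quantum group that is not of Kac type. Crann \cite{Cr2} found the corresponding obstruction for discrete quantum groups, and showed that the version of the property with constant one is self-dual. Weaker properties of $M_*$ are studied in \cite{NZ}. These results all point to one answer: $M_*$ should be operator amenable precisely when $(M,\de)$ is of Kac type and both $(M,\de)$ and its dual are strongly amenable. As far as we know, the problem has remained open, even for Kac algebras.

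In this paper we solve it for all locally compact quantum groups, and the answer is a different one. The algebra $M_*$ is operator amenable if and only if the \emph{Drinfeld double} of $(M,\de)$ is amenable (Theorem~\ref{main}). It follows that operator amenability is self-dual and always holds with constant one. For the bicrossed product of a matched pair $G_1,G_2\subset G$, the condition becomes amenability of the ambient group $G$ (Theorem~\ref{bicross}). Two examples then show that the expected answer fails in both directions.

Our starting point is the method by which Desmedt, Quaegebeur and Vaes \cite{DQV} construct invariant means on bicrossed products. They average over one of the two building blocks, land in the fixed point algebra, and apply a mean of the other block there. The Drinfeld double is also built from two blocks, namely $(M,\de)$ and its dual. We average over the dual in the same way, and then let a virtual diagonal of $M_*$ play the part of the second mean. The difficulty is that a virtual diagonal need not be positive. We therefore express non-amenability by a row norm and a column norm being small at the same time, a property that survives completely bounded maps. The use of row and column norms in place of positivity is taken from Pisier \cite{Pi}. The use of the Powers--St{\o}rmer inequality on $\B(\cH)$ follows Bekka \cite{Be}, and the weighted trace behind Lemma~\ref{row} is that of Woronowicz \cite{Wo2}.

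\section{Preliminaries}

Tensor products of von Neumann algebras are spatial, and we use leg numbering. Inner products are linear in the first variable. We write $\omega_{\zeta,\zeta'}=\langle\,\cdot\,\zeta,\zeta'\rangle$, $\omega_\zeta=\omega_{\zeta,\zeta}$ and $\zeta^*=\langle\,\cdot\,,\zeta\rangle$.

The following facts are in \cite{KV1,KV2}. Let $(M,\de)$ be a locally compact quantum group, acting on the GNS space $H$ of its left Haar weight, and let $(\Mh,\deh)$ be its dual. The multiplicative unitary $W\in M\ot\Mh$ and the one of the dual, $\Wh=W_{21}^*$, satisfy
\begin{equation}\label{pent}
W_{12}W_{13}W_{23}=W_{23}W_{12},\quad \de(x)=W^*(1\ot x)W,\quad (\iota\ot\de)(\Wh)=\Wh_{13}\Wh_{12}.
\end{equation}
There is also a unitary $W'\in\Mh'\ot M$ with $\de(x)=W'(x\ot1)W'^*$. The antipode is $S=R\tau_{-i/2}$. If $J,\hat J$ are the modular conjugations of the left Haar weights, then
\[
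R(x)=\hat Jx^*\hat J,\quad \de R=(R\ot R)\dop,\quad (\hat J\ot J)W(\hat J\ot J)=W^*,\quad (R\ot\hat R)(W)=W.
\]
The modular group of the left Haar weight satisfies $\de\sigma_t=(\tau_t\ot\sigma_t)\de$. A single non-singular positive operator $P$ implements both scaling groups: $\tau_t$ and $\hat\tau_t$ are restrictions of $\operatorname{Ad}P^{it}$. Moreover $P^{it}$ commutes with $J$, and $P^{it}\ot P^{it}$ commutes with $W$. We say that $(M,\de)$ is of \emph{Kac type} if $\tau$ is trivial.

A \emph{corepresentation} on a Hilbert space $\cH$ is a unitary $X\in M\ot\B(\cH)$ with $(\de\ot\iota)(X)=X_{13}X_{23}$. Its coefficients are the elements $X(\xi,f)=(\iota\ot\omega_{f,\xi})(X)$. Its contragredient is the corepresentation $X^c=(R\ot\top)(X)$ on $\overline{\cH}$, where $b^\top\bar\xi=\overline{b^*\xi}$. The coefficients belong to the domain of $S$, and $S(X(\xi,f))=X(f,\xi)^*$; see \cite[Theorem 1.6]{Wo1} and \cite{Ku}. In terms of $P$, this gives
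\begin{equation}\label{antipode}
X^c(\bar\xi,\bar f)^*\,P^{1/2}\subset P^{1/2}\,X(\xi,f).
\end{equation}
We also need Fell absorption: both $W_{12}X_{13}$ and $X_{13}W_{12}$ are equivalent to a multiple of $W$. Indeed, $W_{12}X_{13}=X_{23}W_{12}X_{23}^*$, and the other case follows by taking contragredients, since $W^c\cong W$.

Let $N,L$ be von Neumann algebras and let $n\in L^*$ be a functional, not necessarily normal. As in \cite[Section 5]{DQV}, the slice map $\iota\ot n:N\ot L\to N$ is defined by $\omega((\iota\ot n)(x))=n((\omega\ot\iota)(x))$ for $\omega\in N_*$. It is an $N$-bimodule map with completely bounded norm $\|n\|$. It commutes with normal $*$-homomorphisms and normal slice maps applied to $N$.

\section{Amenability and operator amenability}

A net of unit vectors $(\xi_i)$ is \emph{almost invariant} for a corepresentation $X$ if $(\iota\ot\omega_{\xi_i})(X)\to1$ $\sigma$-weakly. Equivalently, $\|X(\zeta\ot\xi_i)-\zeta\ot\xi_i\|\to0$ for all $\zeta\in H$. We follow the terminology of \cite{DQV}.

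\begin{defi}
A \emph{left invariant mean} (LIM) is a state $m$ on $M$ with $(\iota\ot m)\de(x)=m(x)1$ for all $x\in M$. The quantum group $(M,\de)$ is \emph{amenable} if it has a LIM. It is \emph{strongly amenable} if $W$ has almost invariant vectors.
\end{defi}

Strong amenability implies amenability, and it is equivalent to the existence of a bounded left approximate unit in $\Mh_*$ \cite[Section 3]{BT}. The next two lemmas are standard.

\begin{lemma}\label{kesten}
If $X$ has almost invariant vectors, then $\|(\mu\ot\iota)(X)\|=1$ for every normal state $\mu$. Otherwise, the infimum of these norms is $0$.
\end{lemma}
\begin{proof}
The first statement is clear. If there are no almost invariant vectors, we find a finite average $\mu$ of vector states and $c>0$ such that $a=(\mu\ot\iota)(X)$ satisfies $\operatorname{Re}(1-a)\geq c$. So the contraction $a$ does not have $1$ in its spectrum, and $(a+a^2)/2$ has spectral radius less than $1$. The powers of this operator are the slices of $X$ by the convolution powers of $(\mu+\mu*\mu)/2$.
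\end{proof}

\begin{lemma}\label{invstate}
If $(M,\de)$ is amenable and $X$ is a corepresentation on $\cH$, there is a state $\theta$ on $\B(\cH)$ with $(\iota\ot\theta)(X^*(1\ot b)X)=\theta(b)1$ for all $b$.
\end{lemma}
\begin{proof}
Take $\theta(b)=m((\iota\ot\omega)(X^*(1\ot b)X))$, with $m$ a LIM and $\omega$ a normal state.
\end{proof}

The product of $M_*$ is $\omega*\mu=(\omega\ot\mu)\de$, and the operator space projective tensor square of $M_*$ is $(M\ot M)_*$ \cite{ER}. For $d\in(M\ot M)_*$ and $\omega\in M_*$, put
\[
\omega\cdot d=(\omega\ot d)(\de\ot\iota),\qquad d\cdot\omega=(d\ot\omega)(\iota\ot\de).
\]

\begin{defi}
An \emph{approximate diagonal} is a bounded net $(d_i)$ in $(M\ot M)_*$ such that
\[
\|\omega\cdot d_i-d_i\cdot\omega\|\to0\quad\text{and}\quad\|(d_i\de)*\omega-\omega\|\to0\qquad\text{for all }\omega\in M_*.
\]
The algebra $M_*$ is \emph{operator amenable} if it has an approximate diagonal.
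\end{defi}

By \cite{R1}, this is equivalent to the definition by completely bounded derivations. A weak$^*$ cluster point $d\in(M\ot M)^*$ of an approximate diagonal is a \emph{virtual diagonal}. It gives a map $E:M\ot M\to M$ with
\begin{equation}\label{virt}
E:=(\iota\ot d)(\de\ot\iota)=(d\ot\iota)(\iota\ot\de),\qquad E\de=\iota .
\end{equation}

\section{The Drinfeld double}

\begin{defi}
The \emph{Drinfeld double} of $(M,\de)$ is $M_D=M\ot\Mh$ with the comultiplication
\[
\de_D(z)=Z^*z_{34}Z,\qquad Z=\Wh_{24}W_{13}\Wh_{23}.
\]
The \emph{adjoint action} is the map $\ad:M\to\Mh\ot M$ given by $\ad(x)=\Wh^*(1\ot x)\Wh$. A state $m$ on $M$ is \emph{$\ad$-invariant} if $(\iota\ot m)\ad(x)=m(x)1$ for all $x\in M$.
\end{defi}

Thus $\de_D(x\ot y)=W_{32}\de(x)_{13}\deh(y)_{24}W_{32}^*$, which is the convention of \cite{NV}. The double is a locally compact quantum group \cite{BV}. We denote its multiplicative unitary by $W_D$.

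From now on, the label $h$ marks the leg on which a corepresentation lives. Corepresentations $X$ of $(M,\de)$ and $Y$ of $(\Mh,\deh)$ on the same space are \emph{compatible} if
\begin{equation}\label{comp}
W_{12}X_{1h}Y_{2h}=Y_{2h}X_{1h}W_{12}.
\end{equation}
In that case, the formula for $\de_D$ shows that $X_{1h}Y_{2h}$ is a corepresentation of the double. Applying $R\ot\hat R\ot\top$ to \eqref{comp}, we see that $X^c$ and $Y^c$ are compatible as well. For any corepresentation $V$ of the double, the relation $Z^*V_{34h}Z=V_{12h}V_{34h}$ can be rewritten as
\begin{equation}\label{move}
ZV_{34h}^*=V_{34h}^*\,Z\,V_{12h}.
\end{equation}

We now describe a concrete model of the regular corepresentation of the double. It lives on $H\ot H$, placed in the legs $3$ and $4$. Define the normal $*$-homomorphism $\kappa:M\to M'$ by $\kappa(x)=JR(x)^*J$, and put
\[
\pi(x)=\bigl((\iota\ot\kappa)\de(x)\bigr)_{43},\qquad \Pi=\operatorname{Ad}\bigl((\iota\ot\kappa)(W')\bigr)_{43}:M\ot M\to\B(H\ot H).
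\]
Then $\Pi$ is a normal $*$-homomorphism with $\Pi(x\ot x')=x_3\,\pi(x')$.

\begin{prop}\label{model}
Put $X_{1h}=W_{13}$ and $Y=(\iota\ot\Pi\de)(\Wh)$, where $h=34$.
\begin{itemize}
\item[(i)] For $x\in M\ot M$, we have $X_{1h}\bigl((\iota\ot\Pi)(\de\ot\iota)(x)\bigr)_{1h}X_{1h}^*=\bigl((\Pi\ot\iota)(\iota\ot\de)(x)\bigr)_{h1}$.
\item[(ii)] The corepresentations $X$ and $Y$ are compatible. The corepresentation $U=X_{1h}Y_{2h}$ commutes with $(P^{it})^{\ot4}$, and \eqref{move} holds with $U$ in place of $Z$.
\item[(iii)] A multiple of $U$ is equivalent to a multiple of $W_D$. In particular, the double is strongly amenable if and only if $U$ has almost invariant vectors.
\end{itemize}
\end{prop}
\begin{proof}
From $W=(\hat J\ot J)W^*(\hat J\ot J)$ and $\de R=(R\ot R)\dop$, we get $W(1\ot\kappa(x))W^*=(\iota\ot\kappa)\dop(x)$. By coassociativity,
\begin{equation}\label{cov}
X(1\ot\pi(x))X^*=(\iota\ot\pi)\dop(x).
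\end{equation}
Together with $X\de(x)_{13}X^*=x_3$, this proves (i) on elementary tensors, and hence in general.

Put $Y'=(\iota\ot\pi)(\Wh)$ and $A=(\iota\ot\kappa)(\Wh)\in\Mh\ot M'$. By \eqref{pent},
\[
Y_{2h}=Y'_{2h}\Wh_{23},\qquad Y'_{2h}=A_{23}\Wh_{24}.
\]
Formula \eqref{cov} gives $W_{12}X_{1h}Y'_{2h}=Y'_{2h}X_{1h}$, and the pentagon equation gives $X_{1h}\Wh_{23}=\Wh_{23}X_{1h}W_{12}$. These two relations imply \eqref{comp}, and also
\[
U=W_{12}^*A_{23}Z .
\]
Each factor commutes with $(P^{it})^{\ot4}$. Since $W_{12}^*A_{23}$ commutes with $(M_D)_{34}$, the unitary $U$ implements $\de_D$ just as $Z$ does. This proves (ii).

By (ii), we have $UV_{12h}=V_{34h}UV_{34h}^*$ for every corepresentation $V$ of the double. For $V=W_D$, the left hand side is also equivalent to a multiple of $W_D$, by Fell absorption. The last statement of (iii) follows from Lemma~\ref{kesten}.
\end{proof}

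\section{Operator amenability and the Drinfeld double}

We first introduce the row norm used in the main proof. Let $Q$ be the positive operator on $L^2(\R)$ with $(Q^{it}f)(s)=f(s-t)$, and put
\[
K=H\ot H\ot L^2(\R),\qquad \rho=P\ot P\ot Q .
\]
The algebra $M_D$ acts on the first two factors of $K$, which keep the leg numbers $1$ and $2$. Choose an orthonormal basis $(e_j)$ of $K$ as a union of bases of the spectral subspaces of $\rho$ for the intervals $[2^n,2^{n+1})$. Then $\sum_j|\langle\zeta,\rho^{1/2}e_j\rangle|^2=\|\rho^{1/2}\zeta\|^2$ for all $\zeta\in K$, where the right hand side is infinite outside the domain of $\rho^{1/2}$.

A \emph{column} over a von Neumann algebra $N\subset\B(\cL)$ is a bounded operator $y:\cL\to K\ot\cL$ whose entries $y[\zeta]=(\zeta^*\ot1)y$ belong to $N$. A subscript on a column indicates the leg occupied by $\cL$. With $(g_a)$ an orthonormal basis of $\cL$, define $\rn{y}\in[0,\infty]$ by
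\begin{equation}\label{rownorm}
\rn{y}^2=\sup_{F\text{ finite}}\Bigl\|\sum_{j\in F}y[\rho^{1/2}e_j]\,y[\rho^{1/2}e_j]^*\Bigr\|=\sup_{\|\xi\|=1}\sum_a\|\rho^{1/2}(1\ot\xi^*)yg_a\|^2 .
\end{equation}
This is a seminorm with values in $[0,\infty]$, lower semicontinuous for the weak operator topology. By lower semicontinuity in $\xi$, the last supremum may be taken over a dense set of unit vectors. For a vector $v\in K$, viewed as a column over $\mathbb{C}$, we have $\rn{v}=\|\rho^{1/2}v\|$.

The seminorm does not change if we replace $y$ by $y\ot1$, by $(\rho^{it}\ot1)y$, or by $(1\ot u)yu'$ with $u,u'$ unitary. Since it is the norm of a row, every column $y$ over $N\ot L$ satisfies
\begin{equation}\label{cb}
\rn{(\iota\ot\iota\ot n)(y)}\leq\|n\|\,\rn{y}\qquad\text{for all }n\in L^*.
\end{equation}

\begin{lemma}\label{row}
Let $X$ and $Y$ be corepresentations of $(M,\de)$ and $(\Mh,\deh)$ on $\cH$, not necessarily compatible. Consider $V=X_{1h}Y_{2h}$ on $K\ot\cH$ and $V^c=X^c_{1h}Y^c_{2h}$ on $K\ot\overline{\cH}$. Then
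\begin{equation}\label{transp}
V^c(\bar\xi,\bar f)^*\rho^{1/2}\subset\rho^{1/2}V(\xi,f)\qquad\text{for all }\xi,f\in\cH.
\end{equation}
Suppose moreover that $V$ commutes with $\rho^{it}\ot u_t$ for some unitaries $u_t$. If $y$ is a column over $\B(\cL)$, where $\cL$ occupies a leg $l$ different from $h$, then
\[
\rn{V_{12h}\,y_l}=\rn{y}.
\]
\end{lemma}
\begin{proof}
Let $(f_b)$ be an orthonormal basis of $\cH$. Then $V(\xi,f)=\sum_bX(\xi,f_b)\ot Y(f_b,f)$ weakly, and similarly for $V^c$. So \eqref{transp} follows by applying \eqref{antipode} to each term and pairing with two vectors in the domain of $\rho^{1/2}$.

For the second statement, assume first that all vectors $(1\ot g^*)yg'$, with $g,g'\in\cL$, are in the domain of $\rho^{1/2}$. Take a finite sum $\xi=\sum_kg'_k\ot\xi_k\in\cL\ot\cH$. Fix $a$ and put $\zeta_k=(1\ot g_k'^*)yg_a$. By \eqref{transp} and the unitarity of $V^c$,
\begin{align*}
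\sum_b\|\rho^{1/2}(1\ot\xi^*)V_{12h}(yg_a\ot f_b)\|^2
&=\sum_b\Bigl\|\sum_kV^c(\bar\xi_k,\bar f_b)^*\rho^{1/2}\zeta_k\Bigr\|^2\\
&=\Bigl\|\sum_k\rho^{1/2}\zeta_k\ot\bar\xi_k\Bigr\|^2 .
\end{align*}
The result is the same as for $V=1$. Hence $\rn{V_{12h}y_l}=\rn{y\ot1}=\rn{y}$.

For general $y$, put $y^{(n)}=(e^{-(\log\rho)^2/n}\ot1)y$. These columns satisfy the assumption above and converge strongly to $y$. They are Gaussian averages of the columns $(\rho^{it}\ot1)y$. Both $\rn{y}$ and $\rn{V_{12h}y_l}$ are convex, weakly lower semicontinuous functions of $y$, invariant under $\rho^{it}\ot1$. So each of them is the limit of its values at $y^{(n)}$.
\end{proof}

The lemma applies to $Z$, to $W_{13}\Wh_{23}$, and to $W$ and $\Wh$ separately, with $u_t$ equal to $P^{it}$ or $P^{it}\ot P^{it}$. The next proposition is the quantitative form of non-amenability that we need.

\begin{prop}\label{split}
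Suppose that the double is not strongly amenable, and let $0<\delta<1$. Put $V=X^c_{1h}Y^c_{2h}$, with $X,Y$ as in Proposition~\ref{model}, and let $\cH$ be its space. There exist a unit vector $\eta\in K$ with $\|\rho^{-1/2}\eta\|\leq2$ and a column $y$ over $\B(\cH)$ with the following property. For every state $\theta$ on $\B(\cH)$, the column
\[
y^\theta=(\iota\ot\iota\ot\theta)\bigl(V_{34h}^*\,y_h\,V_{34h}\bigr)
\]
over $M_D$ satisfies
\[
\|y^\theta-\eta\ot1\|\leq\delta\qquad\text{and}\qquad\rn{Zy^\theta}\leq\delta .
\]
\end{prop}
\begin{proof}
Put $\varepsilon=\delta^2/2$. Note that $V$ is a corepresentation of the double and that $V^c=U$. We proceed in three steps.

1) \emph{Choice of $\eta$.} The algebra $M_D$ is in standard form on $H\ot H$. By Lemma~\ref{kesten} and Proposition~\ref{model}, there is a unit vector $\eta_0\in H\ot H$ with $\|(\omega_{\eta_0}\ot\iota)(U)\|\leq\varepsilon$. Choose a unit vector $f\in L^2(\R)$ in the spectral subspace of $Q^{1/2}$ for $[1-\varepsilon,1+\varepsilon]$. Define $\eta\in K=L^2(\R,H\ot H)$ by
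\[
\eta(s)=f(s)(P^{is}\ot P^{is})\eta_0 .
\]
The isometry that sends $f$ to $\eta$ intertwines $Q^{it}$ and $\rho^{it}$. Hence $\|\rho^{1/2}\eta-\eta\|\leq\varepsilon$ and $\|\rho^{-1/2}\eta\|\leq2$. Since $U$ commutes with $(P^{it})^{\ot4}$, the operator $(\omega_\eta\ot\iota)(U)$ is an average of unitary conjugates of $(\omega_{\eta_0}\ot\iota)(U)$. Therefore
\begin{equation}\label{small}
\|(\omega_{\eta,\rho^{1/2}\eta}\ot\iota)(U)\|\leq2\varepsilon .
\end{equation}

2) \emph{Construction of $y$.} Let $\mathcal{C}$ be the $\sigma$-weakly compact convex set of all $p\in\B(K\ot\cH)$ with $0\leq p\leq1$. For a finite set $F$ of indices and $p\in\mathcal{C}$, put
\[
\Psi_F(p)=(\omega_\eta\ot\iota)(1-p)+\sum_{j\in F}(\omega_{\rho^{1/2}e_j}\ot\iota)(VpV^*)\ \geq0 .
\]
Let $r=\sum_ak_a^2f_af_a^*$ be a density operator of finite rank on $\cH$, with $k_a>0$ and $(f_a)$ orthonormal. Put
\[
\rho_F=\sum_{j\in F}(\rho^{1/2}e_j)(\rho^{1/2}e_j)^*,\qquad r_0=\eta\eta^*\ot r,\qquad r_1=V^*(\rho_F\ot r)V .
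\]
Then $\Tr(r\Psi_F(p))=\Tr(r_0(1-p))+\Tr(r_1p)$. Take for $p$ the support of $(r_0-r_1)_+$. The Powers--St{\o}rmer inequality $\|r_0^{1/2}-r_1^{1/2}\|_2^2\leq\|r_0-r_1\|_1$ of \cite{PS} gives
\[
\Tr(r\Psi_F(p))=\tfrac12\bigl(\Tr r_0+\Tr r_1-\|r_0-r_1\|_1\bigr)\leq\Tr(r_0^{1/2}r_1^{1/2}).
\]
We have $\rho_F\leq\rho$ as quadratic forms, so that $\rho_F^{1/2}\leq\rho^{1/2}$. Using this and \eqref{transp}, we find
\begin{align*}
\Tr(r_0^{1/2}r_1^{1/2})&=\sum_{a,b}k_ak_b\,\langle V(f_a,f_b)\eta,\ \rho_F^{1/2}V(f_a,f_b)\eta\rangle\\
&\leq\sum_{a,b}k_ak_b\,\langle U(\bar f_a,\bar f_b)V(f_a,f_b)\eta,\ \rho^{1/2}\eta\rangle\\
&=\langle UV_{12h}(\eta\ot\chi),\ \rho^{1/2}\eta\ot\chi\rangle,
\end{align*}
where $\chi=\sum_ak_a\bar f_a\ot f_a$ is a unit vector in the legs $34h$. Since $UV_{12h}=V_{34h}UV_{34h}^*$, the last number is at most $2\varepsilon$, by \eqref{small}.

We have shown that $\sup_r\min_{p\in\mathcal{C}}\Tr(r\Psi_F(p))\leq2\varepsilon$. The function $\Tr(r\Psi_F(p))$ is affine in each variable and $\sigma$-weakly continuous in $p$. By the minimax theorem \cite{Fan}, the minimum and the supremum can be exchanged. So the compact set $\{p\in\mathcal{C}\mid\Psi_F(p)\leq2\varepsilon\}$ is non-empty. These sets decrease as $F$ grows, and we choose $p$ in their intersection.

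Put $y=p(\eta\ot1)$. From $(1-p)^2\leq1-p$ and $yy^*\leq p$, we get
\[
\|y-\eta\ot1\|\leq\delta\qquad\text{and}\qquad\rn{Vy}\leq\delta .
\]

3) \emph{The columns $y^\theta$.} The estimate $\|y^\theta-\eta\ot1\|\leq\delta$ is immediate. By \eqref{move},
\[
Z\,V_{34h}^*\,y_h\,V_{34h}=V_{34h}^*\,Z\,(Vy)_h\,V_{34h}.
\]
By Lemma~\ref{row}, this column has seminorm $\rn{Vy}\leq\delta$. As $Z$ does not act on the leg $h$, inequality \eqref{cb} gives $\rn{Zy^\theta}\leq\delta$.
\end{proof}

The vector $\eta$ cannot itself be approximated by a vector of small seminorm. Indeed, for $v\in K$,
\begin{equation}\label{third}
1\leq\|v-\eta\|+|\langle v,\eta\rangle|\leq\|v-\eta\|+2\rn{v}.
\end{equation}
We are ready for the main result.

\begin{theorem}\label{main}
For a locally compact quantum group $(M,\de)$, the following are equivalent.
\begin{itemize}
\item[(a)] The algebra $M_*$ is operator amenable.
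\item[(b)] The algebra $M_*$ has an approximate diagonal consisting of states.
\item[(c)] The Drinfeld double is amenable.
\item[(d)] The Drinfeld double is strongly amenable.
\item[(e)] The dual $(\Mh,\deh)$ is amenable, and $(M,\de)$ has an $\ad$-invariant LIM.
\end{itemize}
\end{theorem}
\begin{proof}
Clearly (b) implies (a). The rest of the proof has four parts.

1) \emph{(d) implies (b) and (e).} We use the notation of Proposition~\ref{model}. Let $(\xi_i)$ be almost invariant for $U$. The same net is then almost invariant for $(\de\ot\iota\ot\iota)(U)=X_{0h}U_{12h}$. Hence it is almost invariant for $X$, and then also for $Y_{2h}=X_{1h}^*U$.

Put $d_i=\omega_{\xi_i}\Pi$, a normal state on $M\ot M$, and let $\zeta\in H$ be a unit vector. Proposition~\ref{model}(i) gives
\[
\|\omega_\zeta\cdot d_i-d_i\cdot\omega_\zeta\|\leq2\|X^*(\zeta\ot\xi_i)-\zeta\ot\xi_i\|\to0 .
\]
Since $(\Pi\de\ot\iota)(W)$ is the flip of $Y^*$, we have $((d_i\de)*\omega_\zeta)(x)=\omega_{Y^*(\zeta\ot\xi_i)}(x\ot1)$ for $x\in M$. So $(d_i\de)*\omega_\zeta\to\omega_\zeta$ in norm. The functionals $\omega_\zeta$ span $M_*$, and (b) follows.

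In particular, $M_*$ has a bounded left approximate unit, so that the dual is amenable. Let $m$ be a weak$^*$ cluster point of the states $x\mapsto\omega_{\xi_i}(x_3)$ on $M$. We have $X_{1h}^*x_3X_{1h}=\de(x)_{13}$ and $Y_{2h}^*x_3Y_{2h}=\ad(x)_{23}$. Hence $m$ is an $\ad$-invariant LIM.

2) \emph{(e) implies (c).} This is the two-step averaging of \cite{DQV}; see also \cite{Cr1}. Let $\hat m$ be a LIM on $(\Mh,\deh)$ and $m$ an $\ad$-invariant LIM on $(M,\de)$. For $z\in M_D$, put $x=(\iota\ot\hat m)(z)$. Then
\[
(\iota\ot\iota\ot\iota\ot\hat m)\de_D(z)=(\iota\ot\ad)\de(x).
\]
Slicing the last leg with $m$ gives $m(x)1$. So $m\circ(\iota\ot\hat m)$ is a LIM on the double.

3) \emph{(c) implies (d).} Suppose that (c) holds and (d) does not. Apply Proposition~\ref{split} with $\delta<1/3$, and take for $\theta$ a state as in Lemma~\ref{invstate} for the corepresentation $V$. Then $y^\theta=v\ot1$ for some $v\in K$. We have $\|v-\eta\|\leq\delta$ and, by Lemma~\ref{row}, $\rn{v}=\rn{Zy^\theta}\leq\delta$. This contradicts \eqref{third}.

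4) \emph{(a) implies (d).} Let $d$ be a virtual diagonal and let $E$ be as in \eqref{virt}. Suppose that (d) fails, and apply Proposition~\ref{split} with $\delta<1$ such that $3\|d\|\delta<1$.

We first average over the dual. It is amenable, because $M_*$ has a bounded left approximate unit. Take for $\theta$ a state as in Lemma~\ref{invstate} for the corepresentation $Y^c$ of $(\Mh,\deh)$. Since $V_{34h}=X^c_{3h}Y^c_{4h}$, the column $y^\theta$ is trivial in the leg $4$. So $y^\theta=w_3$ for a column $w$ over $M$, and $\|w-\eta\ot1\|\leq\delta$. Put $z=\Wh_{23}w_3$, again a column over $M$. Then $Zy^\theta=\Wh_{24}W_{13}z_3$, and Lemma~\ref{row} gives
\begin{equation}\label{z}
\rn{W_{13}z_3}\leq\delta .
\end{equation}

Next, we apply the virtual diagonal. Define a column over $M\ot M$ and a vector in $K$ by
\[
w'=\Wh_{24}z_3=\Wh_{24}\Wh_{23}w_3,\qquad v=(\iota\ot d)(w').
\]
By \eqref{pent}, applying $\de$ to the last leg of $w'$ gives $\Wh_{25}w'_{34}$. The second expression for $E$ in \eqref{virt} therefore yields
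\begin{equation}\label{Ew}
(\iota\ot E)(w')=\Wh_{23}(v\ot1).
\end{equation}
If we replace $w$ by $\eta\ot1$, then $w'$ becomes $(\iota\ot\de)(\Wh_{23}(\eta\ot1))$. As $E\de=\iota$, formula \eqref{Ew} shows that $v$ becomes $\eta$. The map $w\mapsto v$ is linear of norm at most $\|d\|$, so that
\[
\|v-\eta\|\leq\|d\|\,\delta .
\]

Now use the first expression for $E$ in \eqref{Ew}. With $d$ acting on the legs $4$ and $5$, it gives
\[
\Wh_{23}(v\ot1)=(\iota\ot\iota\ot d)\bigl(\Wh_{25}\,W_{34}^*z_4W_{34}\bigr).
\]
Multiply by $W_{13}$ and use the pentagon equation in the form $W_{13}W_{34}^*=W_{34}^*W_{13}W_{14}$. We get
\[
W_{13}\Wh_{23}(v\ot1)=(\iota\ot\iota\ot d)\bigl(\Wh_{25}\,W_{34}^*\,W_{13}\,(W_{14}z_4)\,W_{34}\bigr).
\]
By Lemma~\ref{row}, the left hand side has seminorm $\rn{v}$. In the column on the right, we can remove, without changing the seminorm, first $\Wh_{25}$ by Lemma~\ref{row}, then $W_{34}^*$ and $W_{34}$, and then $W_{13}$ by Lemma~\ref{row} again. What remains is the column in \eqref{z}. So \eqref{cb} gives $\rn{v}\leq\|d\|\,\delta$. Inequality \eqref{third} now reads $1\leq3\|d\|\delta$, a contradiction.
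\end{proof}

\begin{cor}\label{dual}
The algebra $M_*$ is operator amenable if and only if $\Mh_*$ is.
\end{cor}
\begin{proof}
Consider the isomorphism $\Theta(z)=(WzW^*)_{21}$ of $M\ot\Mh$ onto $\Mh\ot M$. By \eqref{comp}, we have $(\Theta\ot\iota)(U)=Y_{1h}X_{2h}$, and $(Y,X)$ is a compatible pair for $(\Mh,\deh)$. The coefficients of $U$ span a $\sigma$-weakly dense subspace of $M_D$, by Proposition~\ref{model}(iii). Hence $\Theta$ is an isomorphism between the two doubles, and Theorem~\ref{main} applies.
\end{proof}

For $M=L^\infty(G)$ the adjoint action is trivial, and (e) says that $G$ is amenable. So Theorem~\ref{main} and Corollary~\ref{dual} contain the theorems of Johnson and Ruan.

\section{Operator amenability and the bicrossed product construction}

We recall the construction from \cite{VV}, in the notation of \cite{DQV}. Let $G_1,G_2$ be closed subgroups of a locally compact group $G$. They form a \emph{matched pair} if multiplication is a homeomorphism of $G_1\times G_2$ onto an open subset of $G$ with negligible complement. Almost everywhere, we define $\alpha_g(s)\in G_2$ and $\beta_s(g)\in G_1$ by
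\[
gs^{-1}=\alpha_g(s)^{-1}\beta_s(g),\qquad g\in G_1,\ s\in G_2 .
\]
Put $M_k=L^\infty(G_k)$, with comultiplication $\de_k$ and multiplicative unitary $W_k$. Define $\alpha:M_2\to M_1\ot M_2$ and $\beta:M_1\to M_1\ot M_2$ by $\alpha(f)(g,s)=f(\alpha_g(s))$ and $\beta(f)(g,s)=f(\beta_s(g))$.

The \emph{bicrossed product} $(M,\de)$ is the crossed product $M$ generated by $\alpha(M_2)$ and $\Mh_1\ot1$, with the comultiplication determined by
\begin{equation}\label{bW}
\Wh=(\mathsf{W}\ot1)\bigl(1\ot(\iota\ot\alpha)(\Wh_2)\bigr),\qquad \mathsf{W}=(\beta\ot\iota)(W_1)\in\Mh\ot\Mh_1 .
\end{equation}
It satisfies $\de\alpha=(\alpha\ot\alpha)\de_2$. Its dual is the bicrossed product with the roles of $G_1$ and $G_2$ exchanged. The dual action $\hat\alpha:M\to\Mh_1\ot M$ is trivial on $\alpha(M_2)$ and sends $W_1\ot1$ to $(W_1)_{12}(W_1)_{13}$. So \eqref{bW} gives
\begin{equation}\label{dualact}
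(\iota\ot\hat\alpha)(\Wh)=\mathsf{W}_{12}\Wh_{13},
\end{equation}
where the three legs are $\Mh$, $\Mh_1$ and $M$.

We use the following results of \cite[Theorems 13 and 15]{DQV}. The quantum group $(M,\de)$ is amenable, and even strongly amenable, exactly when $G_2$ is amenable. The same holds for the dual and $G_1$. Moreover, let $\hat m_1$ and $m_2$ be LIMs on $\Mh_1$ and $M_2$. Then $T=(\hat m_1\ot\iota)\hat\alpha$ maps $M$ into $\alpha(M_2)$, and $m_2\alpha^{-1}T$ is a LIM on $(M,\de)$.

Thus amenability of $(M,\de)$ and of its dual depends only on the two subgroups. Operator amenability depends on the ambient group.

\begin{theorem}\label{bicross}
Let $(M,\de)$ be the bicrossed product of a matched pair $G_1,G_2\subset G$. Then $M_*$ is operator amenable if and only if $G$ is amenable.
\end{theorem}
\begin{proof}
Identify $M_2$ with $L^\infty(G/G_1)$ through $t\mapsto tG_1$, and write $g\cdot t$ for the action of $G$. The subgroup $G_2$ then acts through $\de_2$. The subgroup $G_1$ acts through $\gamma:M_2\to M_1\ot M_2$, where $\gamma(f)(g,t)=f(g\cdot t)$.

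1) \emph{We have $\ad(\alpha(f))=(\beta\ot\alpha)\gamma(f)$ for all $f\in M_2$.} Conjugation by the first factor in \eqref{bW} turns $\alpha(f)$ into $(\beta\ot\alpha)\alpha(f)$. This is the image under $\iota\ot\iota\ot\alpha$ of the function $(g,s,t)\mapsto f(\alpha_{\beta_s(g)}(t))$. Conjugation by the second factor replaces $s$ by $t^{-1}s$ in this function.

Put $k=\beta_s(g)$ and $k'=\beta_{t^{-1}s}(g)$. Then $gs^{-1}\in G_2k$ and $gs^{-1}t\in G_2k'$, so that $kt=(k\cdot t)k'$. Hence $k't^{-1}=(k\cdot t)^{-1}k$, which says that $\alpha_{k'}(t)=k\cdot t$. This proves the formula.

2) \emph{If $M_*$ is operator amenable, then $G$ is amenable.} By Theorem~\ref{main}, the dual is amenable, and so is $G_1$. Let $m$ be an $\ad$-invariant LIM and put $m_2=m\alpha$. Then $m_2$ is a LIM on $M_2$, and $(\iota\ot m_2)\gamma(f)=m_2(f)1$ by 1). So $m_2$ is invariant under $G_1$ and $G_2$, which generate $G$. A group with an amenable closed subgroup $G_1$ and an invariant mean on $L^\infty(G/G_1)$ is amenable \cite{Ey}.

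3) \emph{If $G$ is amenable, then $M_*$ is operator amenable.} The subgroup $G_1$ is amenable, hence so is the dual of $(M,\de)$. Also, $A(G_1)=(\Mh_1)_*$ is operator amenable \cite{R1}. By Theorem~\ref{main}, there is a LIM $\hat m_1$ on $\Mh_1$ such that
\[
(\iota\ot\hat m_1)(W_1^*(1\ot b)W_1)=\hat m_1(b)1\qquad\text{for all }b\in\Mh_1 .
\]
Applying $\beta$, we get the same formula with $\mathsf{W}$ in place of $W_1$. By \eqref{dualact},
\[
(\iota\ot\hat\alpha)\ad(x)=\Wh_{13}^*\,\mathsf{W}_{12}^*\,\hat\alpha(x)_{23}\,\mathsf{W}_{12}\,\Wh_{13}.
\]
Slicing the middle leg with $\hat m_1$, we find that $T=(\hat m_1\ot\iota)\hat\alpha$ satisfies $(\iota\ot T)\ad=\ad\circ\,T$.

Let $m_2$ be the restriction to $L^\infty(G/G_1)$ of a topologically left invariant mean on $L^\infty(G)$. It is invariant under convolution by every probability measure on $G$. So it is a LIM on $M_2$, and $(\iota\ot m_2)\gamma(f)=m_2(f)1$. Then $m=m_2\alpha^{-1}T$ is a LIM on $(M,\de)$. For $x\in M$ and $T(x)=\alpha(f)$, part 1) gives
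\[
(\iota\ot m)\ad(x)=\beta\bigl((\iota\ot m_2)\gamma(f)\bigr)=m_2(f)1=m(x)1 .
\]
So condition (e) of Theorem~\ref{main} holds.
\end{proof}

\section{Examples}

We give one example against each direction of the expected answer. In both, we use that the left Haar weight of a bicrossed product is the dual weight of the left Haar measure of $G_2$ \cite{VV}.

{\sc Example 1.} \emph{A Kac algebra which, together with its dual, is strongly amenable, and for which $M_*$ is not operator amenable.}

Take the discrete group $G=PGL_2(\Q)$ and the images in $G$ of the subgroups
\[
G_1=\left\{\begin{pmatrix}a&-b\\ b&a\end{pmatrix}\ \Big|\ (a,b)\neq(0,0)\right\},\qquad
G_2=\left\{\begin{pmatrix}a&b\\ 0&1\end{pmatrix}\ \Big|\ a\neq0\right\}.
\]
The group $G_1\cong\Q(i)^*/\Q^*$ acts simply transitively on the projective line over $\Q$, and $G_2$ is the stabilizer of a point. So we have a matched pair.

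The left Haar weight is dual to the counting measure, hence it is a trace. So is its composition with $R$, the right Haar weight. It follows that the scaling group is trivial and the modular element is central, so that $(M,\de)$ is a Kac algebra. The group $G_1$ is abelian and $G_2$ is solvable. Therefore $(M,\de)$ and its dual are strongly amenable. But $G$ contains a non-abelian free group. By Theorem~\ref{bicross}, $M_*$ is not operator amenable.

{\sc Example 2.} \emph{A quantum group that is not of Kac type and for which $M_*$ is operator amenable.}

Let $G$ be the group of maps $x\mapsto ax+b$ of $\R$, with $a\neq0$. Let $G_1$ be the stabilizer of $0$ and $G_2$ the stabilizer of $1$. Then $G_1G_2=\{a+b\neq0\}$, and we have a matched pair. Its bicrossed product is the quantum $ax+b$ group of Baaj and Skandalis, studied in \cite{VV}. Since $G$ is solvable, $M_*$ is operator amenable by Theorem~\ref{bicross}.

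For completeness, we check that the scaling group is non-trivial. Identify $G_2$ with $\R\setminus\{1\}$ through $s\mapsto s^{-1}(0)$. The Haar measure becomes $dx/|1-x|$. If $g\in G_1$ has slope $a\neq1$, then $\alpha_g(x)=ax$ has the non-constant Radon--Nikodym derivative
\[
c_g(x)=\frac{|a|\,|1-x|}{|1-ax|}.
\]
The modular group of the dual weight fixes $\alpha(M_2)$ pointwise, and $\sigma_t(\lambda_g)=\lambda_g\alpha(c_g^{it})$ for the canonical unitaries $\lambda_g\in M$ \cite{Ha}. By \cite[Equation (2)]{DQV}, for almost every $g$ we have $\dop(\lambda_g)=(\lambda_g\ot1)C_g$ with a unitary $C_g\in\alpha(M_2)\ot M$.

Suppose that $\tau$ is trivial. Then $\dop\sigma_t=(\sigma_t\ot\iota)\dop$. Evaluating this at $\lambda_g$, and using that $M_2$ is commutative, we get $\de_2(c_g^{it})=1\ot c_g^{it}$ for all $t$. This forces $c_g$ to be constant, a contradiction.

\end{document}
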